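\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\td}{\tilde}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Thom}{\mathrm{Thom}}
\newcommand{\HTQ}{\mathrm{H10}(\Q)}

\title[Realizing cohomology classes by submanifolds]{Realizing cohomology classes by submanifolds:\\ From self-intersections to rational points}
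\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in each codimension $q \geq 3$, and in all large enough dimensions, deciding whether an integral cohomology class of a closed manifold is represented by an embedded submanifold is equivalent to Hilbert's tenth problem over the rational numbers.
With mod $2$ coefficients the same holds for even $q$, while the problem is decidable for odd $q$.
We also show that representability by a submanifold is not determined by the completions of a manifold at all primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S: introduction}

We determine how hard it is to decide whether a cohomology class of a smooth manifold is represented by an embedded submanifold.
It is exactly as hard as deciding whether a system of polynomial equations has a rational solution, which is Hilbert's tenth problem over $\Q$.
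To be precise, fix a codimension $q \geq 3$ and a dimension $m$, with $m \geq 2q+10$ if $q$ is even and $m \geq 2q+18$ if $q$ is odd.
One algorithm turns any system of equations into a closed simply connected $m$-manifold $M$ and a class $x \in H^q(M;\Z)$ that is represented by a co-oriented submanifold if and only if the system has a rational solution.
A second algorithm turns any pair $(M,x)$ into a system with the same property.
These dimensions are close to optimal, as the question is decidable when $m \leq 2q+7$.
With mod $2$ coefficients we obtain the same equivalence in even codimension and decidability in odd codimension.
These statements make up \cref{T: main}.

The question goes back to Thom \cite{Tho54}, and it marks the point at which geometric models of cohomology have to leave submanifolds behind.
In the geometric cohomology introduced by Lipyanskiy \cite{Lip14}, and developed with its products by Friedman, Medina-Mardones, and Sinha \cite{FMS22}, cochains are represented by proper co-oriented maps from manifolds with corners.
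The simplest cocycles are embedded submanifolds, which multiply by intersecting, and one would like to know when they suffice.
Thom reduced this to a lifting problem.
He showed that submanifolds represent all integral classes of degree one or two and a non-zero multiple of every class, and he found classes that they do not represent.
Further obstructions and examples appear in \cite{BHK02, GS13, CG24}, twisted coefficients are treated in \cite{GJS26}, and the multiples needed when one does not ask for an embedding are estimated in \cite{Roz23}.
The usual method is to evaluate cohomology operations, one prime at a time.
We show in \cref{T: profinite} that this method can never yield a complete criterion: two classes can be indistinguishable after completion at every prime although only one of them is represented by a submanifold.

The equations come from intersection theory.
If $W$ represents $x$, then Pontryagin classes of its normal bundle push forward to integral classes $u$ and $u'$ of $M$.
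Steenrod operations on $x$ determine these classes modulo $3$ or $5$, and so can prevent them from vanishing.
On the other hand, the self-intersection formula for $W$ says that $uu'$ is divisible by $x$.
In a suitable manifold this becomes an arbitrary system of bilinear equations in the coordinates of $u$ and $u'$.
The equations are homogeneous, which is why rational rather than integral solutions appear.
Our second algorithm rests on the fact that this homogeneity is present for every $M$ and $x$.

The closest earlier work is on undecidability in homotopy theory.
\v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek, and Wagner \cite{CKMVW14} proved that extending maps is undecidable by encoding equations in Whitehead products, and we use their encoding.
Manin \cite{Man23} studied the extension problem for general targets, and Manin and Weinberger \cite{MW24} proved undecidability results for immersing and embedding a given manifold in Euclidean space.
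In those problems a prescribed map or tangent bundle supplies inhomogeneous terms, and one arrives at equations over $\Z$.
In Thom's problem only $x$ is prescribed, and to our knowledge its algorithmic status has not been determined before.
Weight gradings on Thom spaces were used to realize multiples of classes by Papadima \cite{Pap85} and by Buijs, Cantero Mor\'an, and Cirici \cite{BCC20}, and their use to clear denominators belongs to the theory of $p$-universal spaces \cite{BMSS98}.
We combine such a grading with Ekedahl's polynomial models of homotopy types \cite{Eke02} in order to realize the class itself.

Our main theorem is an equivalence, and we prove nothing about Hilbert's tenth problem over $\Q$ itself.
Either answer to that problem transfers to Thom's.
We also leave open the closed manifolds whose dimensions lie between the two ranges above; for integral classes of even degree these are the dimensions $2q+8$ and $2q+9$.

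\section*{Conventions}

Manifolds are smooth and have no boundary, and $\dim(M) = m$.
Submanifolds are embedded and are closed as subsets.
We use singular cohomology, which agrees with geometric cohomology on manifolds \cite{FMS22}.
For a class $u$ and a homotopy class $\sigma$ of the same degree, $\langle u, \sigma \rangle$ is the value of $u$ on the Hurewicz image of $\sigma$.

We write $\Z_p$ for the $p$-adic integers.
For a set of primes $S$, we write $\Z_{(S)}$ for the ring of rational numbers whose denominators are prime to $S$.
A cdga is a commutative differential graded algebra over $\Q$, and $\Omega_i$ is the cdga of polynomial forms on the $i$-simplex.
Our reference for Sullivan's functor $A_{PL}$ and for minimal models is \cite{BG76}.

\section{Realizable classes}\label{S: realizable}

In this section we recall Thom's criterion, state the main theorem, and dispose of its decidable cases.

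\subsection{Submanifolds and Thom spaces}

A submanifold $W \subset M$ of codimension $q$ is \textbf{co-oriented} if its normal bundle is oriented.
It is then a geometric cocycle in the sense of \cite{FMS22}, and it represents a class in $H^q(M;\Z)$, the pullback of the Thom class of its normal bundle.
Without a co-orientation it represents a class in $H^q(M;\F_2)$.

We treat the two situations together.
In the \textbf{integral case} we let $G = \Z$ and $T = MSO(q)$, and in the \textbf{mod $2$ case} we let $G = \F_2$ and $T = MO(q)$.
In both cases $U \in H^q(T;G)$ is the Thom class.

\begin{theorem}[Thom \cite{Tho54}]\label{T: Thom}
A class $x \in H^q(M;G)$ is represented by a submanifold, co-oriented in the integral case, if and only if there is a map $f \colon M \to T$ with $f^*U = x$.
\end{theorem}

\begin{definition}
A class $x \in H^q(X;G)$ of a CW complex $X$ is \textbf{realizable} if $x = f^*U$ for some $f \colon X \to T$.
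\end{definition}

Every finite complex is homotopy equivalent to an open subset of a Euclidean space, so statements about finite complexes are also statements about submanifolds of open manifolds.

If $c$ is a characteristic class of the universal bundle, we write $Uc$ for its image under the Thom isomorphism.
For $c$ and $c'$ of even degree we have
\begin{equation}\label{E: self-intersection}
	(Uc)(Uc') = U \cdot (Ucc').
\end{equation}
When $f$ is the collapse map of $W$, the class $f^*(Uc)$ is the pushforward to $M$ of the class $c$ of the normal bundle, and \eqref{E: self-intersection} is the self-intersection formula for $W$.

\subsection{The decision problems}

\begin{definition}
An instance of the problem $\Thom(m,q;G)$ is a finite simplicial complex, promised to be homeomorphic to a closed smooth $m$-manifold, together with a simplicial $q$-cocycle with coefficients in $G$.
The question is whether its class is realizable.

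An instance of $\HTQ$ is a finite system of polynomial equations with integer coefficients.
The question is whether it has a rational solution.

Two problems are \textbf{equivalent} if there are algorithms converting the instances of each into instances of the other with the same answer.
\end{definition}

\begin{theorem}\label{T: main}
Let $q \geq 3$.
\begin{enumerate}
	\item The problem $\Thom(m,q;\Z)$ is equivalent to $\HTQ$ if $q$ is even and $m \geq 2q+10$, or if $q$ is odd and $m \geq 2q+18$.
	It is decidable if $m \leq 2q+7$.
	\item The problem $\Thom(m,q;\F_2)$ is equivalent to $\HTQ$ if $q$ is even and $m \geq 4q+10$.
	It is decidable for every $m$ if $q$ is odd.
\end{enumerate}
The equivalences still hold if one allows only simply connected, stably parallelizable manifolds and only classes that are represented by immersions.
\end{theorem}

The two reductions are \cref{T: hardness,T: semilocal}, and the decidable cases are \cref{P: decidable}.
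We assume $q \geq 3$ from now on.

\subsection{The decidable cases}

We use the following result of \v{C}adek, Kr\v{c}\'al, and Vok\v{r}\'inek \cite{CKV17}.
Let $\psi$ be a map of simply connected finite simplicial sets whose homotopy fiber is $k$-connected, with $k \geq 1$.
Then an algorithm decides whether a given map from a finite simplicial set of dimension at most $2k+1$ lifts through $\psi$ up to homotopy.

\begin{proposition}\label{P: decidable}
Realizability is decidable for integral classes on finite complexes of dimension at most $2q+7$.
If $q$ is odd, it is decidable for mod $2$ classes on finite complexes of any fixed dimension.
\end{proposition}

\begin{proof}
Consider $U \colon MSO(q) \to K(\Z,q)$, and let $\iota$ be the fundamental class.
In degrees at most $q+4$, the reduced mod $2$ cohomology of $K(\Z,q)$ has basis $\iota$, $\Sq^2\iota$, $\Sq^3\iota$, and, if $q \geq 4$, $\Sq^4 \iota$.
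These map to $U$, $Uw_2$, $Uw_3$, and $Uw_4$.
For odd $p$ the basis consists of $\iota$, of $\mc P^1\iota$ if $p=3$, and of $\iota^2$ if $q=4$.
These map to $U$, $Up_1$, and $Ue$, where $e$ is the Euler class.
So at every prime the map is a cohomology isomorphism below degree $q+4$ and is injective in degree $q+4$.
Its homotopy fiber is therefore $(q+3)$-connected.
We replace both spaces by finite skeleta of large dimension, find a simplicial map classifying $x$ by search, and apply the quoted result with $k = q+3$.

If $q$ is odd, $MO(q)$ is simply connected and rationally acyclic, so its homotopy groups are finite.
Each Postnikov stage is then modeled by a Kan complex with finitely many simplices in each degree, and there are only finitely many simplicial maps to check.
\end{proof}

\section{From equations to cohomology classes}\label{S: hardness}

In this section we attach a cohomology class to a system of equations.
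We work in one of the following three cases, each of which comes with two degrees $a \leq b$.
\begin{center}
\begin{tabular}{|l|c|c|}
	\hline
	Case & $a$ & $b$ \\ \hline
	Integral, $q$ even & $q+4$ & $q+4$ \\ \hline
	Integral, $q$ odd & $q+4$ & $q+8$ \\ \hline
	Mod $2$, $q$ even & $2q+4$ & $2q+4$ \\ \hline
\end{tabular}
\end{center}
Note that $a$ is even whenever $a = b$.

\begin{theorem}\label{T: hardness}
Let $m \geq 2b+2$.
There is an algorithm that takes a system $\Sigma$ of polynomial equations and returns a closed, simply connected, stably parallelizable $m$-manifold $M$ with a class $x_M \in H^q(M;G)$.
The class $x_M$ is realizable if and only if $\Sigma$ has a rational solution, and it is always represented by an immersion.
\end{theorem}

We first build a finite complex with this property and then pass to a closed manifold by surgery.

\subsection{Probes}

We need a way to force a pushed-forward Pontryagin class to be non-zero.

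\begin{definition}\label{D: probe}
A \textbf{probe} of degree $a$ consists of
\begin{itemize}
	\item a prime $p$ and a cohomology operation $\theta \colon H^q(-;G) \to H^a(-;\F_p)$,
	\item a class $\kappa \in H^a(T;\Z)$ whose reduction mod $p$ is $\theta(U)$,
	\item a finite simply connected complex $C$, a map $g \colon C \to T$, and an element $\sigma \in \pi_a(C)$.
\end{itemize}
We require that the Hurewicz image of $\sigma$ be a non-zero multiple of a class $c \in H_a(C;\Z)$ with $\langle \theta(g^*U), c \rangle \neq 0$.
\end{definition}

It follows that $\langle u, \sigma \rangle \neq 0$ for every $u \in H^a(C;\Z)$ that reduces to $\theta(g^*U)$.

\begin{lemma}\label{L: probes}
In each of the three cases there are probes $(p,\theta,\kappa,C,g,\sigma)$ of degree $a$ and $(p',\theta',\kappa',C',g',\sigma')$ of degree $b$, with $C$ and $C'$ of dimension at most $a+b$, such that
\begin{enumerate}
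	\item $\kappa\kappa' = \nu\kappa''$ for some integral classes $\nu$ and $\kappa''$ of $T$ with $0 < \deg \nu < a$, and
	\item $\kappa = \kappa'$ if $a = b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the integral case, and let $p$ be $3$ or $5$.
By the splitting principle, $\mc P^1 U$ is the reduction of $Up_1$ when $p=3$ and of $U(p_1^2-2p_2)$ when $p=5$.
We take $\theta = \mc P^1$ and let $\kappa$ be this integral class.
Let $C = \Sigma^{q-2}\CP^p$, and let $g$ be the composite
\[
C \subset \Sigma^{q-2}\CP^\infty \simeq \Sigma^{q-2}MSO(2) \to MSO(q).
\]
Then $g^*U$ is the suspension of the generator $y \in H^2(\CP^p)$, and $\mc P^1 y = y^p$ is non-zero on the top cell.
As $C$ is a simply connected suspension, a non-zero multiple of the top cell is spherical.
This gives probes of degrees $q+4$ and $q+8$.
For even $q$ we use the first twice, and for odd $q$ we use one of each.
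Condition (1) holds with $\nu = U$ by \eqref{E: self-intersection}.

Now consider the mod $2$ case, with $q$ even.
The universal bundle has a Thom class with twisted integer coefficients, and its square is an untwisted class $\nu \in H^{2q}(MO(q);\Z)$ that reduces to $U^2$.
Let $\kappa = \nu p_1$.
It reduces to $U^2w_2^2 = (\Sq^2U)^2$, so we take $p=2$ and $\theta(x) = (\Sq^2x)^2$.
We have $\kappa^2 = \nu \cdot (\nu p_1^2)$.

The sum of the hyperplane bundles over $\CP^3 \times (\CP^1)^{q/2-1}$ has real rank $q$, and $ep_1$ evaluates to $\pm 1$ on the base.
Its Thom space therefore provides a class $c \in H_a(MO(q);\Z)$ with $\langle \kappa, c \rangle = \pm 1$.
Rationally $MO(q)$ is $(2q-1)$-connected, and $a \leq 4q-2$, so a non-zero multiple of $c$ is spherical.
We let $C$ be a finite $(a+1)$-skeleton of $MO(q)$ and use this probe twice.
\end{proof}

We fix these probes for the rest of the paper.

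\subsection{Bilinear systems}

\begin{definition}
A \textbf{bilinear system} is a list $B = (B^1, \ldots, B^K)$ of integer matrices with rows and columns indexed by $0, \ldots, N$.
A \textbf{solution} is a pair $z, z' \in \Z^{N+1}$ with $\sum_{i,j} B^k_{ij}z_iz'_j = 0$ for all $k$.
It is \textbf{admissible} if $z_0z'_0 \neq 0$, and it is \textbf{normalized} if $z_0 = z'_0 = 1$.
\end{definition}

\begin{lemma}\label{L: bilinear}
An algorithm converts a system $\Sigma$ of polynomial equations into a bilinear system $B$ such that the following are equivalent:
\begin{enumerate}
	\item $\Sigma$ has a rational solution,
	\item $B$ has a normalized solution,
	\item $B$ has an admissible solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogenize the equations of $\Sigma$ with a new unknown $s$, and add the equation $s = 1 + s_1^2 + s_2^2 + s_3^2 + s_4^2$.
A rational solution of $\Sigma$ gives an integral solution of the new system, by taking $s$ to be a positive common denominator and applying Lagrange's theorem.
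A rational solution of the new system has $s \neq 0$, and so gives a rational solution of $\Sigma$.
Introducing unknowns for monomials, we may assume that all the new equations have degree at most two, and both implications persist.

Call the unknowns $z_1, \ldots, z_N$.
With $z_0 = 1$, each equation has the form $\sum B^k_{ij}z_iz_j = 0$.
Let $B$ consist of these matrices together with those of the forms $z_iz'_0 - z_0z'_i$.
An integral solution $z$ of the quadratic system gives the normalized solution $(z,z)$.
An admissible solution satisfies $z/z_0 = z'/z'_0$, and this vector is a rational solution of the quadratic system.
\end{proof}

\subsection{The complex of a bilinear system}

Let $B$ be a bilinear system.
Following \cite{CKMVW14}, let $A$ be the complex obtained from the wedge of spheres $S^a_0, \ldots, S^a_N$ and $S'^{\,b}_0, \ldots, S'^{\,b}_N$ by attaching $(a+b)$-cells $e_1, \ldots, e_K$, where $e_k$ is attached along the sum of Whitehead products
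\[
\sum_{i,j} B^k_{ij}\, [S^a_i, S'^{\,b}_j].
\]
Let $\xi_i$ and $\xi'_j$ be the cohomology classes dual to the spheres.
By the standard relation between Whitehead and cup products, $\xi_i\xi_{i'} = \xi'_j\xi'_{j'} = 0$, and
\begin{equation}\label{E: cup}
	\langle \xi_i\xi'_j, e_k \rangle = \pm B^k_{ij},
\end{equation}
with a sign that does not depend on $i$, $j$, or $k$.

Let $X$ be the complex obtained by gluing $A$ to $C \vee C'$ along the map
\[
\sigma \vee \sigma' \colon S^a_0 \vee S'^{\,b}_0 \to C \vee C',
\]
and let $\alpha \colon A \to X$ be the resulting map.
The complex $X$ is simply connected and has dimension $a+b$.
Its cells outside $C \vee C'$ have dimension greater than $q+1$, so there is a unique class $x \in H^q(X;G)$ that restricts to $g^*U$ on $C$ and to $g'^*U$ on $C'$.

\begin{lemma}\label{L: sufficient}
If $B$ has a normalized solution, then $x$ is realizable.
\end{lemma}

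\begin{proof}
Let $\gamma = g_*\sigma$ and $\gamma' = g'_*\sigma'$.
Define $f$ to be $g \vee g'$ on $C \vee C'$, to be $z_i\gamma$ on $S^a_i$, and to be $z'_j\gamma'$ on $S'^{\,b}_j$.
This is consistent with the gluing because $z_0 = z'_0 = 1$.
The attaching map of $e_k$ is sent to $\left(\sum B^k_{ij}z_iz'_j\right)[\gamma,\gamma'] = 0$.
So $f$ extends over $X$, and $f^*U = x$.
\end{proof}

For the converse we isolate the cohomological part of the argument, as we will use it twice.

\begin{lemma}\label{L: cohomological}
Suppose $u \in H^a(X;\Z)$ reduces to $\theta(x)$, that $u' \in H^b(X;\Z)$ reduces to $\theta'(x)$, and that $u = u'$ if $a = b$.
If $\alpha^*(uu') = 0$, then $B$ has an admissible solution.
\end{lemma}

\begin{proof}
Let $z_i = \langle \alpha^*u, S^a_i \rangle$ and $z'_j = \langle \alpha^*u', S'^{\,b}_j \rangle$.
Then $z_0 = \langle u|_C, \sigma \rangle$ and $z'_0 = \langle u'|_{C'}, \sigma' \rangle$ are non-zero by \cref{D: probe}.

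If $a < b$, then $\alpha^*(uu') = \sum z_iz'_j\, \xi_i\xi'_j$.
If $a = b$, then $\alpha^*u = \alpha^*u' = \sum z_i\xi_i + \sum z'_j\xi'_j$, and since $a$ is even we have $\alpha^*(uu') = 2\sum z_iz'_j\, \xi_i\xi'_j$.
In both cases \eqref{E: cup} shows that $(z,z')$ is a solution.
\end{proof}

\begin{corollary}\label{C: necessary}
If $x$ is realizable, then $B$ has an admissible solution.
\end{corollary}

\begin{proof}
Suppose $f^*U = x$, and let $u = f^*\kappa$ and $u' = f^*\kappa'$.
These reduce to $\theta(x)$ and $\theta'(x)$ by naturality.
Since $A$ is $(a-1)$-connected, $\alpha^*f^*\nu = 0$.
So $\alpha^*(uu') = \alpha^*f^*(\nu\kappa'') = 0$, and \cref{L: cohomological} applies.
\end{proof}

\subsection{Passing to closed manifolds}

Let $m \geq 2b+2$, and put $t = m-a-b$, so that $t \geq 2$.
Let $L$ be a wedge of spheres $S^t_1, \ldots, S^t_K$, one for each equation.
Let $E$ be the homotopy pushout of
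\[
X \xleftarrow{\ \alpha\ } A = A \times \{*\} \hookrightarrow A \times L.
\]
This is a finite simply connected complex containing $X$.
The projection $A \times L \to A$ induces a retraction $r \colon E \to X$.
The classes dual to the spheres of $L$ give classes $\zeta_k$ in
\[
H^t(E,X) \cong H^t(A \times L, A \times \{*\}).
\]
Products of positive-degree classes of $L$ vanish.
So for any $\eta \in H^*(E;\Z)$ we have, under this excision isomorphism,
\begin{equation}\label{E: excision}
	\eta\, \zeta_k = \alpha^*(\eta|_X) \times \zeta_k.
\end{equation}
Let $\mu \in H_m(E;\Z)$ be the image of $\sum_k e_k \times [S^t_k]$.

\begin{definition}
A map $h \colon M \to E$ from a closed oriented $m$-manifold is \textbf{good} if $h_*[M] = \mu$ and $h$ induces an isomorphism on $H_i(-;\Z)$ for all $i \leq b$.
For such a map we put $x_M = h^*r^*x$.
\end{definition}

\begin{lemma}\label{L: surgery}
There is a good map whose domain is simply connected and stably parallelizable.
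\end{lemma}

\begin{proof}
Whitehead products suspend to zero, so the suspension spectrum of $A$ is a wedge of spheres.
Hence each $e_k$ is represented by a map to $A$ from a closed framed manifold $V_k$.
The union of the $V_k \times S^t_k$ is a framed manifold over $E$ that represents $\mu$.
By surgery below the middle dimension \cite[Theorem 1.2]{Wal99}, it is framed bordant over $E$ to a manifold whose map to $E$ is $\lfloor m/2 \rfloor$-connected.
As $\lfloor m/2 \rfloor \geq b+1$, this map is good.
\end{proof}

\begin{proposition}\label{P: closed}
Let $h \colon M \to E$ be good.
If $B$ has a normalized solution, then $x_M$ is realizable.
If $x_M$ is realizable, then $B$ has an admissible solution.
\end{proposition}

\begin{proof}
The first statement follows from \cref{L: sufficient} by pulling back.

For the second, suppose $f \colon M \to T$ satisfies $f^*U = x_M$.
With any coefficients, $h^*$ is an isomorphism in degrees at most $b$.
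So $f^*\kappa$, $f^*\kappa'$, and $f^*\nu$ are the pullbacks of unique classes $\td u$, $\td u'$, and $\td \nu$ of $E$.
Moreover $\td u$ reduces to $\theta(r^*x)$ and $\td u'$ reduces to $\theta'(r^*x)$.
Let $u$ and $u'$ be the restrictions of $\td u$ and $\td u'$ to $X$.
They reduce to $\theta(x)$ and $\theta'(x)$, and they are equal if $a=b$.

Since $0 < \deg\nu < a$, equation \eqref{E: excision} gives $\td\nu\, \zeta_k = 0$.
Using \eqref{E: excision} once more, we compute
\begin{align*}
	\pm \langle \alpha^*(uu'), e_k \rangle
	&= \langle \td u\, \td u'\, \zeta_k, \mu \rangle \\
	&= \langle f^*(\kappa\kappa')\, h^*\zeta_k, [M] \rangle \\
	&= \pm \langle f^*\kappa''\, h^*(\td\nu\, \zeta_k), [M] \rangle = 0.
\end{align*}
So $\alpha^*(uu') = 0$, and \cref{L: cohomological} applies.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of \cref{T: hardness}]
Let $B$ be the bilinear system of \cref{L: bilinear}.
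By that lemma and \cref{P: closed}, for any good map the class $x_M$ is realizable if and only if $\Sigma$ has a rational solution.
We must explain how to find a good map effectively.

The probes are fixed finite data.
The complex $E$ is built from them using wedges, products, mapping cylinders, and explicit sums of Whitehead products, so we can compute a triangulation of it along with representatives of $r^*x$ and $\mu$.

A closed connected stably parallelizable manifold embeds in some $\R^n$ with trivial normal bundle.
Approximate the projection of a tubular neighborhood to its fiber by a polynomial map with rational coefficients.
This exhibits the manifold, up to diffeomorphism, as a compact component of the zero set along which the polynomial map is a submersion.
Conversely, every such component is stably parallelizable.
These components can be enumerated and triangulated by an algorithm \cite[Chapter 5]{BPR06}.
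We search through them, through the simplicial maps from their iterated barycentric subdivisions to $E$, and through derivations showing that their edge-path groups are trivial.
Goodness is decidable, and by \cref{L: surgery} the search ends.

Finally, the attaching maps of the cells $e_k$ are stably null, so $g \vee g'$ extends to a stable map from $X$ to $T$.
Thus $x_M$ is the pullback of $U$ by a stable map.
Stable maps from $M$ to $T$ are induced by immersions of codimension $q$, co-oriented in the integral case, and such an immersion represents the pullback of $U$ \cite{Wel66, KS78}.
\end{proof}

\section{From cohomology classes to equations}\label{S: converse}

In this section we prove the opposite reduction.
We first express realizability as the existence of an integral point on an affine variety.
By itself this would only lead to Hilbert's tenth problem over $\Z$.
The main step is to show that, on these particular varieties, it is enough to find a point that is integral at finitely many fixed primes.

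\begin{theorem}\label{T: semilocal}
Fix $q$, the coefficients $G$, and a dimension $d \geq q$.
\begin{enumerate}
	\item There is a finite set of primes $S$ with the following property.
	A class $x \in H^q(X;G)$ of a finite complex of dimension at most $d$ is realizable if and only if some map from $X$ to the localization $T_{(S)}$ pulls $U$ back to the image of $x$ in $H^q(X; G \otimes \Z_{(S)})$.
	\item An algorithm converts such a pair $(X,x)$ into a system of polynomial equations that has a rational solution if and only if $x$ is realizable.
\end{enumerate}
\end{theorem}

Let $Y$ be the $d$-th Postnikov stage of $T$.
The map $T \to Y$ is $(d+1)$-connected, so in both statements we may replace $T$ by $Y$.

\subsection{Polynomial models}

Call a map $\Z^n \to \Z^{n'}$ \textbf{numerical} if it is given by polynomials with rational coefficients.

\begin{theorem}[Ekedahl \cite{Eke02}]\label{T: Ekedahl}
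Let $Y$ be a simply connected space with finitely many non-zero homotopy groups, all finitely generated.
Then $Y$ is weakly equivalent to a simplicial set $\bY$ with the following properties.
\begin{enumerate}
	\item Each $\bY_i$ is a set $\Z^{n_i}$, and the face and degeneracy maps are numerical.
	\item $\bY$ is the top of a finite tower of principal twisted Cartesian products with numerical twisting functions.
	The fibers are simplicial abelian groups of type $K(\pi_i(Y),i)$ that are free of finite rank in each degree.
	\item The inclusion of the numerical cochains of $\bY$ into all of its integral cochains is a quasi-isomorphism.
\end{enumerate}
\end{theorem}

Let $R$ be a subring of $\Q$ or a commutative $\Q$-algebra.
A numerical map can be evaluated on $R$-points, so we obtain a simplicial set $\bY(R)$ with $\bY(R)_i = R^{n_i}$.
It is a tower of twisted Cartesian products whose fibers are the original fibers tensored with $R$.
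Hence it is a Kan complex, and $\pi_i(\bY(R)) = \pi_i(Y) \otimes R$, naturally in $R$.
In particular, $\bY(\Z_{(S)})$ is the localization $Y_{(S)}$.

\begin{lemma}\label{L: fibration}
A surjection $R \to R'$ of $\Q$-algebras induces a Kan fibration $\bY(R) \to \bY(R')$.
\end{lemma}

\begin{proof}
We induct up the tower.
At each stage we have a map of twisted products $\Pi \times_\tau D \to \Pi' \times_\tau D'$, where $D \to D'$ is a Kan fibration and $\Pi \to \Pi'$ is a surjection of simplicial abelian groups.
This map factors through $\Pi' \times_\tau D$.
The first factor is a principal fibration for the kernel of $\Pi \to \Pi'$, and the second is a pullback of $D \to D'$.
\end{proof}

Let $\Lambda$ be the minimal model of $Y$.
For a $\Q$-algebra $R$, let $\langle \Lambda \rangle_R$ be the Kan complex whose $i$-simplices are the cdga maps $\Lambda \to \Omega_i \otimes R$.
If $X$ is finite, a simplicial map $X \to \langle \Lambda \rangle_R$ is the same as a cdga map $\Lambda \to A_{PL}(X) \otimes R$.

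\begin{lemma}\label{L: Sullivan}
There are weak equivalences $\rho \colon \bY(R) \to \langle \Lambda \rangle_R$, natural in the $\Q$-algebra $R$.
\end{lemma}

\begin{proof}
Let $A_{\mathrm{poly}} \subset A_{PL}(\bY)$ consist of the forms whose values on the $i$-simplices are given, for each $i$, by an element of $\Omega_i \otimes \Q[y_1, \ldots, y_{n_i}]$.
Dupont's natural contraction \cite{Dup76} shows that integration is a quasi-isomorphism from $A_{\mathrm{poly}}$ to the rational polynomial cochains.
By part (3) of \cref{T: Ekedahl}, the inclusion $A_{\mathrm{poly}} \subset A_{PL}(\bY)$ is then a quasi-isomorphism.
So we may choose the minimal model map to land in $A_{\mathrm{poly}}$.
Evaluation at a point of $R^{n_i}$ gives a cdga map $A_{\mathrm{poly}} \to \Omega_i \otimes R$, and this defines $\rho$.

For $R = \Q$, the composite $\bY \to \bY(\Q) \to \langle \Lambda \rangle_\Q$ is Sullivan's rationalization, so $\rho$ is a weak equivalence.
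For general $R$, both sides are simply connected, with $i$-th homotopy group naturally isomorphic to $\pi_i(Y) \otimes R$.
By the Yoneda lemma, a natural self-map of this functor of $R$ is given by rational polynomials, and an additive one is linear.
So the map on $\pi_i$ is the $R$-linear extension of the isomorphism for $R = \Q$.
\end{proof}

We now define the variety.
Write $G = \Z/\ell$, with $\ell = 0$ or $\ell = 2$.
By part (3) of \cref{T: Ekedahl}, there is a numerical $q$-cochain $\td U$ on $\bY$ whose reduction mod $\ell$ is a cocycle representing $U$.
Let $X$ be a finite ordered simplicial complex of dimension at most $d$, and let $\td x$ be an integral cochain whose reduction mod $\ell$ represents $x$.

\begin{definition}\label{D: variety}
Let $V(R)$ be the set of triples $(F,c,c')$, where $F \colon X \to \bY(R)$ is a simplicial map, $c \in C^{q-1}(X;R)$, $c' \in C^q(X;R)$, and
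\begin{equation}\label{E: variety}
	F^*\td U = \td x + \delta c + \ell c'.
\end{equation}
\end{definition}

A simplicial map $F$ is a choice of a point of $R^{n_i}$ for each $i$-simplex of $X$, subject to the face relations.
So $V(R)$ is the set of solutions in $R$ of a finite system of polynomial equations with rational coefficients.
The system can be computed from $X$ and $\td x$, since it involves only a fixed finite part of $\bY$.
As $\bY$ is a Kan complex, $x$ is realizable if and only if $V(\Z)$ is non-empty.
In the same way, the condition in part (1) of \cref{T: semilocal} says that $V(\Z_{(S)})$ is non-empty.

\subsection{Scaling the Pontryagin classes}

Let $H = H^*(T;\Q)$.
Let $H_0 \subset H$ be the subalgebra generated by $U$ in the integral case, and let $H_0 = \Q$ in the mod $2$ case.
The formality in the next lemma is a special case of results in \cite{BCC20}; we include the short argument.

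\begin{lemma}\label{L: scaling}
The space $T$ is formal, and $H_0$ is a free graded commutative algebra.
There is a map of graded algebras $\phi \colon H \to H \otimes \Q[\lambda]$, with $\lambda$ in degree $0$, that fixes $H_0$, is the identity at $\lambda = 1$, and is a retraction onto $H_0$ at $\lambda = 0$.
\end{lemma}

\begin{proof}
The space $T$ is the mapping cone of $BSO(q-1) \to BSO(q)$ or of $BO(q-1) \to BO(q)$.
These classifying spaces have polynomial rational cohomology on even generators, so the map is modeled by the map $H' \to H''$ that it induces on cohomology.
Thus $A_{PL}(T)$ is quasi-isomorphic to the homotopy pullback of $H' \to H'' \leftarrow \Q$.
Unless $T = MSO(q)$ with $q$ odd, $H' \to H''$ is onto, and the strict pullback is a model with zero differential.
In the remaining case $H'' = H' \oplus H'e$, where $e$ is the Euler class in rank $q-1$.
The path object model of the homotopy pullback then contains the quasi-isomorphic subalgebra $\Q \oplus H'e\, dt$, which again has zero differential.
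So $T$ is formal.

In the integral case we have
\[
H =
\begin{cases}
	\Q \oplus U \cdot \Q[p_1, \ldots, p_{q/2-1}, e], \quad U^2 = Ue, & q \text{ even},\\
	\Q \oplus U \cdot \Q[p_1, \ldots, p_{(q-1)/2}], \quad U^2 = 0, & q \text{ odd}.
\end{cases}
\]
We let $\phi$ fix $U$ and $e$ and multiply each of the displayed $p_i$ by $\lambda$.
In the mod $2$ case we let $\phi$ multiply classes of degree $i$ by $\lambda^i$.
\end{proof}

For a map $F_\lambda \colon X \to \bY(\Q[\lambda])$, we write $F_0$ and $F_1$ for the maps to $\bY(\Q)$ obtained by setting $\lambda = 0$ and $\lambda = 1$.

\begin{proposition}\label{P: curve}
In the integral case there is a map $s \colon K(\Z,q) \to \bY(\Q)$, pulling $U$ back to the fundamental class, with the following property.
If $F \colon X \to \bY(\Q)$ pulls $U$ back to the rational image of $x$, then there is a map $F_\lambda \colon X \to \bY(\Q[\lambda])$ such that
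\[
F_1 \simeq F, \qquad F_0 \simeq s \circ x, \qquad [F_\lambda^*\td U] = x \otimes 1 \in H^q(X;\Q[\lambda]).
\]
In the mod $2$ case, for every $F \colon X \to \bY(\Q)$ there is an $F_\lambda$ with $F_1 \simeq F$ and $F_0$ null-homotopic.
\end{proposition}

\begin{proof}
Let $\Lambda_T$ be the minimal model of $T$.
By \cref{L: scaling} there is a surjective quasi-isomorphism $\Lambda_T \to H$, and so $\phi$ lifts to a cdga map $\Phi \colon \Lambda_T \to \Lambda_T \otimes \Q[\lambda]$.
Let $\pi \colon \Lambda_T \to H_0$ be the composite of $\Lambda_T \to H$ with the retraction.
Let $\epsilon \colon H_0 \to \Lambda_T$ be the lift of the inclusion, which exists because $H_0$ is free.
Two lifts of the same map to $H$ are homotopic, so $\Phi_1 \simeq \mathrm{id}$ and $\Phi_0 \simeq \epsilon\pi$.

The model $\Lambda$ of $Y$ is the subalgebra of $\Lambda_T$ generated in degrees at most $d$.
For degree reasons, $\Phi$, $\pi$, $\epsilon$, and the two homotopies all restrict to $\Lambda$.
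In the integral case the realization of $\pi$ is a map $K(\Q,q) \to \langle \Lambda \rangle_\Q$, and by \cref{L: Sullivan} it defines $s$.

Now regard $\rho F$ as a cdga map $\Lambda \to A_{PL}(X)$.
Composing with $\Phi$ gives a map $\Lambda \to A_{PL}(X) \otimes \Q[\lambda]$, that is, a map $X \to \langle \Lambda \rangle_{\Q[\lambda]}$.
By \cref{L: Sullivan} it is homotopic to $\rho F_\lambda$ for some $F_\lambda$.
The naturality of $\rho$ gives $F_1 \simeq F$ and shows that $\rho F_0$ is homotopic to the map corresponding to $(\rho F)\epsilon\pi$.
In the mod $2$ case this map is constant.
In the integral case $(\rho F)\epsilon$ classifies the rational image of $x$, so $F_0 \simeq s \circ x$.
Finally, $\Phi$ fixes the generator of $\Lambda$ in degree $q$, which represents $U$, and this gives the formula for $[F_\lambda^*\td U]$.
\end{proof}

\subsection{Integral points from semilocal points}

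We next choose $S$.
In the mod $2$ case let $S = \{2\}$.
In the integral case let $J$ be a finite simplicial model for the $(d+1)$-skeleton of $K(\Z,q)$, and represent $s|_J$ by a simplicial map.
This map involves finitely many rational numbers, and we let $S$ be the set of primes dividing their denominators.
In both cases $S$ is independent of $X$ and $x$.
Write $\Z[1/S]$ for the ring obtained by inverting the primes in $S$.

\begin{proposition}\label{P: integral point}
If $V(\Z_{(S)})$ is non-empty, then so is $V(\Z)$.
\end{proposition}

\begin{proof}
Let $v_1 = (F^{(1)}, c_1, c'_1)$ be a point of $V(\Z_{(S)})$.
We will join it by a polynomial curve in $V$ to a point that is integral at all the other primes.

We first construct that second point, $v_0 = (F^{(0)}, c_0, c'_0) \in V(\Z[1/S])$.
In the integral case, $s|_J$ lands in $\bY(\Z[1/S])$.
It pulls $U$ back to the fundamental class with coefficients in $\Z[1/S]$, since $H^q(J;\Z[1/S])$ is torsion-free and the equality holds rationally.
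The class $x$ is classified by a map $X \to J$, and we let $F^{(0)} \colon X \to \bY(\Z[1/S])$ be a simplicial representative of its composite with $s|_J$.
Then \eqref{E: variety} can be solved for $c_0$.
In the mod $2$ case we let $F^{(0)}$ be constant and solve \eqref{E: variety} for $c'_0$, using that $2$ is invertible.

Apply \cref{P: curve} to $F^{(1)}$.
We obtain $F_\lambda$ with $F_1 \simeq F^{(1)}$ and $F_0 \simeq F^{(0)}$ as maps to $\bY(\Q)$.
Evaluation at $0$ and $1$ is a surjection $\Q[\lambda] \to \Q \times \Q$.
So by \cref{L: fibration} we may change $F_\lambda$ by a homotopy and assume that $F_1 = F^{(1)}$ and $F_0 = F^{(0)}$.

Equation \eqref{E: variety} for $F_\lambda$ has a solution $(c_\lambda, c'_\lambda)$ over $\Q[\lambda]$.
In the integral case this is the last assertion of \cref{P: curve}, and in the mod $2$ case we solve for $c'_\lambda$.
At $\lambda = 0$ and $\lambda = 1$ this solution differs from $(c_0,c'_0)$ and $(c_1,c'_1)$ by solutions of the linear equation $\delta c + \ell c' = 0$.
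Correcting by the linear interpolation of these two differences, we obtain a point
\[
v(\lambda) \in V(\Q[\lambda]) \quad \text{with} \quad v(0) = v_0 \quad \text{and} \quad v(1) = v_1.
\]

The coordinates of $v(\lambda)$ are finitely many polynomials.
Write a common denominator of their coefficients as $D_0D_1$, where $D_0$ is prime to $S$ and $D_1$ is a product of primes in $S$.
Choose an integer $n$ with $n \equiv 0 \pmod{D_0}$ and $n \equiv 1 \pmod{D_1}$.
For $p \in S$, both $v(1)$ and $v(n) - v(1)$ are $p$-integral.
For $p \notin S$, both $v(0)$ and $v(n) - v(0)$ are $p$-integral.
So $v(n) \in V(\Z)$.
\end{proof}

\begin{proof}[Proof of \cref{T: semilocal}]
Part (1) is \cref{P: integral point}, together with the inclusion $V(\Z) \subset V(\Z_{(S)})$.

For part (2), we use that for each prime $p$ there is a polynomial $P_p(y, y_1, \ldots, y_k)$ with integer coefficients such that a rational number $y$ lies in $\Z_{(p)}$ if and only if $P_p(y, y_1, \ldots, y_k) = 0$ has a rational solution.
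This goes back to Robinson \cite{Rob49}; see \cite[Chapter 4]{Shl07}.
To the equations defining $V$ we add one such equation for each coordinate and each $p \in S$, and we clear denominators.
The resulting system has a rational solution if and only if $V(\Z_{(S)})$ is non-empty.
By \cref{P: integral point}, this happens if and only if $x$ is realizable.
\end{proof}

\begin{proof}[Proof of \cref{T: main}]
In the three cases of \cref{S: hardness}, the number $2b+2$ is $2q+10$, $2q+18$, and $4q+10$.
So the equivalences follow from \cref{T: hardness} and from \cref{T: semilocal} with $d = m$.
The decidable cases are \cref{P: decidable}.
\end{proof}

\begin{remark}
For finite complexes of dimension at most $d$, and hence for open manifolds of that homotopy dimension, no surgery is needed.
By \cref{L: bilinear,L: sufficient,C: necessary,T: semilocal}, the problem is equivalent to $\HTQ$ as soon as $d \geq a+b$.
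For integral classes of even degree the threshold is therefore exact: the problem is decidable for $d \leq 2q+7$ and is equivalent to $\HTQ$ for $d \geq 2q+8$.
\end{remark}

\section{Failure of the local-global principle}\label{S: local-global}

As an application that does not depend on the status of $\HTQ$, we show in this section that \cref{T: semilocal} has no analogue for completions.
We continue in any of the three cases of \cref{S: hardness}.

\begin{theorem}\label{T: profinite}
There are finite simply connected complexes $X$ and $X'$ of dimension $a+b$, with classes $x \in H^q(X;G)$ and $x' \in H^q(X';G)$, such that
\begin{enumerate}
	\item for every prime $p$ there is a homotopy equivalence of $p$-completions $X^\wedge_p \simeq X'^{\wedge}_p$ under which $x$ corresponds to $x'$, and
	\item $x'$ is realizable but $x$ is not.
\end{enumerate}
\end{theorem}

In particular, cohomology operations with finite coefficients, of any order, cannot characterize the classes represented by submanifolds.

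\subsection{The complex of a ring}

Let $\mc O$ be a commutative ring that is free as an abelian group, with basis $r_0 = 1, r_1, \ldots, r_N$.
Let $I$ be the kernel of the multiplication $\mc O \otimes \mc O \to \mc O$.
A basis of $I$, written in terms of the $r_i \otimes r_j$, is a bilinear system.
We denote the resulting complexes by $A_{\mc O}$ and $X_{\mc O}$ and the resulting class by $x_{\mc O}$.
A solution of the system is a pair of linear maps $z, z' \colon \mc O \to \Z$ such that $z \otimes z'$ vanishes on $I$.

\begin{lemma}\label{L: ring}
If there is a ring homomorphism $\mc O \to \Z$, the system has a normalized solution.
If the system has an admissible solution, there is a ring homomorphism $\mc O \to \Q$.
\end{lemma}

\begin{proof}
A ring homomorphism $z$ gives the normalized solution $(z,z)$.
Conversely, let $(z,z')$ be admissible.
Since $r \otimes r' - rr' \otimes 1$ lies in $I$, we have $z(r)z'(r') = z(rr')z'(1)$.
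Taking $r=1$ shows that $z/z(1) = z'/z'(1)$, and then the identity says that this map is multiplicative.
\end{proof}

\begin{lemma}\label{L: completion}
If the rings $\mc O \otimes \Z_p$ and $\mc O' \otimes \Z_p$ are isomorphic, then there is an equivalence $(X_{\mc O})^\wedge_p \simeq (X_{\mc O'})^\wedge_p$ under which $x_{\mc O}$ corresponds to $x_{\mc O'}$.
\end{lemma}

\begin{proof}
The homotopy groups of $(A_{\mc O'})^\wedge_p$ are finitely generated $\Z_p$-modules, and Whitehead products are $\Z_p$-bilinear on them.
Use the matrix of the ring isomorphism to map the spheres $S^a_i$ of $A_{\mc O}$ to $\Z_p$-linear combinations of the corresponding spheres of $(A_{\mc O'})^\wedge_p$, and do the same for the spheres $S'^{\,b}_j$.
The isomorphism takes $I \otimes \Z_p$ to $I' \otimes \Z_p$.
So each attaching map of $A_{\mc O}$ goes to a combination of attaching maps of $A_{\mc O'}$, which is zero.
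We obtain a map $A_{\mc O} \to (A_{\mc O'})^\wedge_p$.

This map is an isomorphism on mod $p$ cohomology in degrees $a$ and $b$.
Because $I$ is a direct summand of $\mc O \otimes \mc O$, equation \eqref{E: cup} shows that $H^{a+b}(A_{\mc O};\F_p)$ is spanned by products.
So the map is surjective in degree $a+b$, and it is an isomorphism there since $I$ and $I'$ have the same rank.

As the ring isomorphism preserves $1$, our map is the standard inclusion on $S^a_0 \vee S'^{\,b}_0$.
It therefore glues to the completion map of $C \vee C'$, giving a map $X_{\mc O} \to (X_{\mc O'})^\wedge_p$.
This is a mod $p$ equivalence by the Mayer--Vietoris sequence, and it matches the two classes because they are determined on $C \vee C'$.
\end{proof}

\subsection{An example}

We use the classical relation among the subfields of a biquadratic field.

\begin{proof}[Proof of \cref{T: profinite}]
Let $\mc O$ and $\mc O'$ be the maximal orders of
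\[
\Q(\sqrt2) \times \Q(\sqrt{17}) \times \Q(\sqrt{34}) \qquad \text{and} \qquad \Q \times \Q \times \Q(\sqrt2, \sqrt{17}),
\]
respectively.
For every prime $p$, one of $2$, $17$, and $34$ is a square in $\Q_p$.
Indeed, $17$ is a square in $\Q_2$ and $2$ is a square in $\Q_{17}$, while at any other prime the three Legendre symbols have product $1$.

If all three numbers are squares in $\Q_p$, both algebras become $\Q_p^6$ after tensoring with $\Q_p$.
Otherwise, the two that are not squares generate the same quadratic extension $k$ of $\Q_p$, and both algebras become $\Q_p \times \Q_p \times k \times k$.
The rings $\mc O \otimes \Z_p$ and $\mc O' \otimes \Z_p$ are the maximal orders of these algebras, so they are isomorphic.

Let $(X,x) = (X_{\mc O}, x_{\mc O})$ and $(X',x') = (X_{\mc O'}, x_{\mc O'})$.
Statement (1) is \cref{L: completion}.
There is a ring homomorphism $\mc O' \to \Z$, but there is none from $\mc O$ to $\Q$.
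So statement (2) follows from \cref{L: ring,L: sufficient,C: necessary}.
\end{proof}

\begin{corollary}
For every $m \geq 2b+2$ there is a closed simply connected $m$-manifold $M$ with a class in $H^q(M;G)$ that is not represented by a submanifold, although for every prime $p$ its image in $H^q(M; G \otimes \Z_p)$ is the pullback of $U$ by a map $M \to T^\wedge_p$.
\end{corollary}

\begin{proof}
Take the good map of \cref{L: surgery} for the bilinear system of $\mc O$.
The class $x_M$ is not realizable, by \cref{P: closed,L: ring}.
The required maps are the composites $M \to X_{\mc O} \to (X_{\mc O'})^\wedge_p \to T^\wedge_p$.
\end{proof}

\begin{example}
Take $G = \Z$ and $q = 4$.
We obtain a closed simply connected $18$-manifold with a $14$-dimensional homology class that is represented by an immersed manifold and is unobstructed after completion at each prime.
No submanifold represents it, because none of $2$, $17$, and $34$ is the square of a rational number.
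\end{example}

\end{document}
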